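\documentclass{amsart}

\usepackage{amsmath,amssymb}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}

\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem*{rem}{Remark}
\newtheorem*{ex}{Example}

\numberwithin{equation}{section}

\newcommand{\bbA}{\mathbb{A}}
\newcommand{\bbP}{\mathbb{P}}
\newcommand{\bbQ}{\mathbb{Q}}
\newcommand{\bbZ}{\mathbb{Z}}
\newcommand{\Zp}{\mathbb{Z}_p}
\newcommand{\Qp}{\mathbb{Q}_p}
\newcommand{\Fp}{\mathbb{F}_p}
\newcommand{\Fpbar}{\overline{\mathbb{F}}_p}
\newcommand{\Qlbar}{\overline{\mathbb{Q}}_\ell}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cO}{\mathcal{O}}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Frob}{Frob}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\hgt}{ht}
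\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title[Quartic surfaces over the $p$-adics]{Ramanujan's $\tau$-function and the density of quartic surfaces with a $p$-adic point}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The probability that a random hypersurface of degree $d$ in $\bbP^n$ over $\Zp$ has a $\Qp$-point is known to be a rational function of $p$ if $d \le 3$ or $n = 1$. We prove that this fails for quartic surfaces, even if $p$ is large and confined to an arithmetic progression or a Chebotarev class. The probability involves the Fourier coefficients of the level one cusp forms of weights $12$ and $16$, and we determine the leading terms of their contributions. To exclude cancellation, we show that the size of a $p$-adic definable set bounds the Hodge--Tate weights which occur in its measure.
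\end{abstract}

\maketitle

\section{Introduction and results}

Choose a form $f \in \Zp[x_0, \dots, x_n]$ of degree $d \ge 2$ at random, using the Haar measure on its coefficients. Write $\rho_{d,n}(p)$ for the probability that $f$ is \emph{soluble}, i.e., has a non-trivial zero over $\Qp$. For $n \ge 2$ and $(d,n) \ne (2,2)$, Poonen and Voloch \cite{PV} proved that these numbers are the local factors of the density of everywhere locally soluble hypersurfaces over $\bbQ$. They have been computed for quadrics \cite{BCFJK}, for plane cubics \cite{BCF1}, for binary forms of any degree \cite{BCFG} and, by Beneish and Keyes \cite{BK2}, for cubics in any number of variables. In each case the answer is a rational function of $p$. This raises the question: is $\rho_{d,n}(p)$ a rational function of $p$ for all $d$ and $n$?

Related families suggest being generous about the meaning of this question. Curves of bidegree $(2,2)$ in $\bbP^1 \times \bbP^1$ again have a rational density \cite{FHP}. For curves $y^2 = f(x,z)$ with $f$ quartic, one has to leave out small primes \cite{BCF2}. For superelliptic and generalized Fermat curves, the rational function can also depend on a congruence class of $p$ \cite{BK1,AKK}. So one should ask only for rationality at large primes in a fixed congruence class. The theory of Denef and Loeser \cite{DL} expresses $\rho_{d,n}(p)$ through traces of Frobenius on motives. This leaves room for non-rational behaviour, but does not tell which motives occur. As far as we know, no pair $(d,n)$ with a negative answer was known.

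We show that the answer is negative for quartic surfaces. By the results above, the degree $4$ is the smallest possible.

\begin{thm}\label{thm:main}
Let $K/\bbQ$ be a finite Galois extension and let $\cC$ be a conjugacy class of $\Gal(K/\bbQ)$. There is no rational function $R$ over $\bbQ$ such that $\rho_{4,3}(p) = R(p)$ for all sufficiently large primes $p$ with Frobenius class $\cC$.
\end{thm}

Taking $K$ cyclotomic, we see in particular that $\rho_{4,3}$ is not rational on the primes of any arithmetic progression $a \bmod m$ with $(a,m) = 1$.

The obstruction can be made explicit. By a \emph{trace function} we will mean a finite sum $\sum_V R_V(p)\, t_V(p)$. Here $V$ runs through irreducible $\ell$-adic Galois representations whose largest Hodge--Tate weight is $0$, the number $t_V(p)$ is the trace of Frobenius on $V$, and the $R_V$ are rational functions. The $R_V$ are uniquely determined, and the largest of their degrees is the \emph{height} of the trace function. Let $\tau(p)$ and $\tau_{16}(p)$ be the $p$-th coefficients of the normalized level one cusp forms of weights $12$ and $16$. Then $1$, $\tau(p)/p^{11}$ and $\tau_{16}(p)/p^{15}$ are three of the functions $t_V$.

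\begin{thm}\label{thm:top}
There is a trace function $\varepsilon$ of height at most $-17$ such that for all large $p$,
\[
1 - \rho_{4,3}(p) = \frac{1}{2p^{16}}
\Bigg( \sum_{j=0}^{16} \frac{(-1)^j}{j!}
- \frac{47}{128 \cdot 10!} \cdot \frac{\tau(p)}{p^{11}}
- \frac{15}{16!} \cdot \frac{\tau_{16}(p)}{p^{15}} \Bigg) + \varepsilon(p).
\]
\end{thm}

We do not compute $\varepsilon$. As a real number, the term with $\tau(p)$ is $O(p^{-21.5})$, which is far below our estimate $O(p^{-17})$ for the measure of the quartics that we do not analyse. Hence comparing sizes does not rule out that this term cancels. Cancellation is excluded by the following general result.

\begin{thm}\label{thm:def}
Let $(X_p)_p$ be a definable family of subsets of $\Zp^r$ and let $m \in \bbZ$. Then the measure $\mu(X_p)$ is a trace function. If $\mu(X_p) = O(p^m)$, then its height is at most $m$.
\end{thm}

The first assertion is essentially contained in \cite{DL}. For the second one, we use that the motivic measure of Cluckers and Loeser \cite{CL1} involves no subtraction. The idea of extracting information from point counts through Hodge--Tate weights is taken from Ito \cite{Ito} and from van den Bogaart and Edixhoven \cite{BE}. The cusp forms enter through Birch's formula \cite{Bir} for the moments of point counts of elliptic curves.

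\medskip

Section~\ref{sect:not} collects notation and the facts we need about modular forms. In Section~\ref{sect:first}, we compute the measure of the largest family of insoluble quartics. Heights are defined in Section~\ref{sect:height}, and Theorem~\ref{thm:def} is proved in Section~\ref{sect:results}. Section~\ref{sect:proofs} starts with a sketch of how these parts fit together and then gives the proofs of Theorems~\ref{thm:top} and~\ref{thm:main}. Some remaining questions are discussed in Section~\ref{sect:open}.

\section{Notation}\label{sect:not}

\subsection{Notation concerning $\Qp$}

The prime $p$ varies and is always at least $5$. Implied constants do not depend on $p$. We write $\mu$ for the Haar probability measure on $\Zp^r$, and we identify the quartic forms in $\Zp[x_0, \dots, x_3]$ with $\Zp^{35}$. The reduction of $f$ modulo $p$ is $\bar f$. A vector in $\Zp^4$ is \emph{primitive} if it is not divisible by $p$.

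A family of sets $X_p \subset \Zp^r$ is \emph{definable} if it is given by one formula without parameters in the Denef--Pas language \cite{Pas}. This language has sorts for the field, the residue field and the value group, and it has symbols for the valuation and the angular component.

\subsection{Galois representations}

Fix a prime $\ell$. A \emph{representation} is a continuous finite-dimensional representation $V$ of $\Gal(\overline{\bbQ}/\bbQ)$ over $\Qlbar$ which is unramified at almost all primes and Hodge--Tate at $\ell$. This class is closed under subquotients and tensor products. By the \emph{weights} of $V$ we always mean its Hodge--Tate weights, normalized so that $\Qlbar(-1)$ has weight $1$. We write $t_V(p)$ for the trace of the geometric Frobenius at $p$, so that $t_{V(-1)}(p) = p \cdot t_V(p)$. Representations with finite image have only the weight $0$.

\subsection{Elliptic curves and cusp forms}\label{subsect:ell}

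The symbol $\sum_E$ stands for the sum over the $\Fp$-isomorphism classes of elliptic curves $E$ over $\Fp$, and $\Aut E$ is the group of $\Fp$-automorphisms fixing the origin. Given $E$, we put $N := \#E(\Fp)$ and denote the eigenvalues of Frobenius by $\alpha$ and $\beta$. Thus
\[
p = \alpha\beta, \qquad N = (\alpha - 1)(\beta - 1).
\]
Put $P_k := \alpha^k + \alpha^{k-1}\beta + \dots + \beta^k$. Let $S_k$ be the space of cusp forms of weight $k$ and level one, and let $T_p$ be the Hecke operator. The formula of Birch and Ihara (see \cite{Bir,KP}) reads
\begin{equation}\label{eq:birch}
\sigma_k(p) := \sum_E \frac{P_k}{\#\Aut E} =
\begin{cases}
p & \text{if } k = 0,\\
0 & \text{if $k$ is odd},\\
-1 - \tr(T_p \mid S_{k+2}) & \text{if $k \ge 2$ is even}.
\end{cases}
\end{equation}
For $k \le 16$, the only non-zero spaces $S_k$ are $S_{12}$ and $S_{16}$. Both have dimension one.

Each eigenform in $S_k$ has a two-dimensional representation whose traces are its Hecke eigenvalues \cite{Del}. Its weights are $0$ and $k-1$ \cite{Fal1}, and it remains irreducible on every open subgroup of $\Gal(\overline{\bbQ}/\bbQ)$ \cite{Rib}. We write $V_{12}$ and $V_{16}$ for the representations with traces $\tau(p)$ and $\tau_{16}(p)$.

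\section{Computing a first density}\label{sect:first}

Most insoluble quartics reduce to a pair of conjugate quadrics. Such a pair meets in a curve of genus one, and solubility is usually decided on that curve.

\subsection{Pairs of conjugate quadrics}

By a \emph{quartic curve} we mean the transversal intersection $C \subset \bbP^3$ of two quadrics $g_1 = 0$ and $g_2 = 0$ over $\Fp$. It is a smooth, geometrically connected curve of genus one which is embedded by a complete linear system of degree $4$. The forms $g_1, g_2$ are a basis of the quadratic forms vanishing on $C$. The restriction map from quartic forms to the $16$-dimensional space $H^0(C, \cO(4))$ is surjective.

\begin{defn}
A quartic form over $\Fp$ is \emph{elliptic} if it equals $q(g_1, g_2)$, where $g_1, g_2$ define a quartic curve $C$ and $q$ is an anisotropic binary quadratic form over $\Fp$. Let $A_p \subset \Zp^{35}$ be the set of those $f$ for which $\bar f$ is elliptic and which have no primitive zero modulo $p^2$.
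\end{defn}

The family $(A_p)_p$ is definable, and all elements of $A_p$ are insoluble.

Over $\Fpbar$, the form $q(g_1, g_2)$ is a product of two independent linear combinations of $g_1$ and $g_2$. These are irreducible, as $C$ lies in no plane. So an elliptic form determines its curve $C$. Conversely, each $C$ belongs to exactly $p(p-1)^2/2$ elliptic forms, this being the number of possible $q$.

Fix an elliptic form $q(g_1, g_2)$, and choose lifts $Q, G_1, G_2$ of $q, g_1, g_2$ to $\Zp$. The quartics with this reduction are the forms
\[
f = Q(G_1, G_2) + p h, \qquad h \in \Zp^{35}.
\]
Let $s_f \in H^0(C, \cO(4))$ be the restriction of $\bar h$ to $C$. As $f$ varies, $s_f$ is uniformly distributed.

\begin{lem}\label{lem:lift}
In this situation, the following holds.
\begin{enumerate}
\item $f \in A_p$ if and only if $s_f$ has no zero in $C(\Fp)$.
\item If $s_f$ has a simple zero in $C(\Fp)$, then $f$ is soluble.
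\end{enumerate}
\end{lem}

\begin{proof}
(1) Let $x \in \Zp^4$ be primitive. Since $q$ is anisotropic, $p$ divides $f(x)$ if and only if $\bar x \in C(\Fp)$. In that case $p^2$ divides $Q(G_1(x), G_2(x))$, so $f(x) \equiv p\,h(x)$ modulo $p^2$.

(2) At a simple zero of $s_f$, the three surfaces defined by $g_1$, $g_2$ and $\bar h$ meet transversally. By Hensel's lemma, the point lifts to a common zero of $G_1$, $G_2$ and $h$. This is a zero of $f$.
\end{proof}

\subsection{Sections without rational zeros}

For a line bundle $\cL$ on an elliptic curve $E$ over $\Fp$, let $z(E, \cL)$ be the number of global sections of $\cL$ with no zero in $E(\Fp)$. Let $n_e$ be the number of elements of order $e$ in $E(\Fp)$. For $e \in \{1, 2, 4\}$, put
\[
b_e(N) := \frac{1}{N} \binom{N/e}{16/e}.
\]
This is a polynomial in $N$ of degree $16/e - 1$. Finally, put
\begin{equation}\label{eq:W}
W(p, N) := \sum_{j=0}^{15} (-1)^j \binom{N}{j} \big(p^{16-j} - 1\big) + (p-1)\, b_1(N).
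\end{equation}

\begin{lem}\label{lem:sections}
Let $\cH$ run through the $N$ classes of line bundles of degree $4$ on $E$. Then
\[
\frac{1}{N} \sum_{\cH} z(E, \cH^{\otimes 4})
= W(p, N) + (p-1)\big(n_2\, b_2(N) + n_4\, b_4(N)\big).
\]
\end{lem}

\begin{proof}
Put $\cL := \cH^{\otimes 4}$, and regard subsets $D \subset E(\Fp)$ as reduced divisors. Inclusion--exclusion on the non-zero sections gives
\[
z(E, \cL) = \sum_{D} (-1)^{\#D} \big(p^{h^0(\cL(-D))} - 1\big).
\]
By Riemann--Roch, $h^0(\cL(-D)) = 16 - \#D$ if $\#D \le 15$. If $\#D \ge 16$, then $h^0(\cL(-D))$ is $1$ for $\cL \cong \cO(D)$ and $0$ otherwise. So it remains to show that the number of pairs $(\cH, D)$ with $\cO(D) \cong \cH^{\otimes 4}$ is $N \sum_{e \mid 4} n_e\, b_e(N)$.

This is a subset sum problem, which we treat by characters as in \cite{LW}. Identify $\Pic^4(E)$ and $\Pic^{16}(E)$ with $E(\Fp)$ by summing divisors. Then we are counting pairs $(y, D)$ with $y \in E(\Fp)$, $\#D = 16$ and $\sum_{x \in D} x = 4y$. Their number is
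\[
\sum_{\chi^4 = 1} \ \sum_{\#D = 16} \ \prod_{x \in D} \chi(x),
\]
where $\chi$ runs through the characters of $E(\Fp)$ of order dividing $4$. If $\chi$ has order $e$, then the inner sum is the coefficient of $u^{16}$ in
\[
\prod_{x \in E(\Fp)} (1 + \chi(x) u) = \big(1 - (-u)^e\big)^{N/e}.
\]
Since $16/e$ is even, this coefficient is $\binom{N/e}{16/e} = N b_e(N)$. There are $n_e$ characters of order $e$, and the claim follows.
\end{proof}

\subsection{The measure of $A_p$}

Define
\[
\kappa(p) := p^{-51} \cdot \frac{p(p-1)^2}{2} \cdot \#\PGL_4(\Fp).
\]
This is a rational function of $p$ of degree $-51 + 3 + 15 = -33$, with leading coefficient $\frac12$.

\begin{prop}\label{prop:A}
We have
\[
\mu(A_p) = \kappa(p) \sum_E \frac{W(p, N) + (p-1)\big(n_2\, b_2(N) + n_4\, b_4(N)\big)}{\#\Aut E}.
\]
\end{prop}

\begin{proof}
Each reduction has measure $p^{-35}$, and $s_f$ is uniformly distributed on a set of $p^{16}$ elements. By Lemma~\ref{lem:lift}~(1), we get
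\[
\mu(A_p) = p^{-51} \cdot \frac{p(p-1)^2}{2} \cdot \sum_C z(C, \cO(4)),
\]
where $C$ runs through the quartic curves in $\bbP^3$.

By the Hasse bound, each $C$ has a rational point. So it is isomorphic to an elliptic curve $E$, which is unique up to isomorphism. Conversely, each line bundle $\cH$ of degree $4$ on $E$ gives $\#\PGL_4(\Fp)$ embeddings of $E$ as a quartic curve with $\cO(1) \cong \cH$. Two embeddings have the same image if and only if they differ by an automorphism of the curve underlying $E$, and there are $N \cdot \#\Aut E$ such automorphisms. Hence
\[
\sum_C z(C, \cO(4)) = \#\PGL_4(\Fp) \sum_E \frac{1}{N \cdot \#\Aut E} \sum_{\cH} z(E, \cH^{\otimes 4}).
\]
Now apply Lemma~\ref{lem:sections}.
\end{proof}

\section{Trace functions and their height}\label{sect:height}

\subsection{Definition of the height}

Consider $\Qlbar$-valued functions which are defined on all large primes, and identify two of them if they agree on all large primes. They form a vector space over the field of rational functions $\Qlbar(L)$, where $L$ acts as multiplication by $p$.

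\begin{defn}
A \emph{trace function} is an element of the $\Qlbar(L)$-span of the functions $t_V$, where $V$ runs through all representations. A representation is \emph{normalized} if it is irreducible and its largest weight is $0$.
\end{defn}

\begin{lem}\label{lem:basis}
The functions $t_V$, with $V$ running through the isomorphism classes of normalized representations, are a basis of the trace functions over $\Qlbar(L)$.
\end{lem}

\begin{proof}
They span, because traces are additive and each irreducible representation has a normalized Tate twist. Suppose there is a non-trivial linear relation. After clearing denominators, it becomes a non-trivial $\Qlbar$-linear relation between functions $t_{V(-j)}$, with $V$ normalized and $j \ge 0$. These representations $V(-j)$ are irreducible. They are pairwise non-isomorphic, since $j$ is the largest weight of $V(-j)$. By Chebotarev's theorem and continuity, the relation holds between their characters on the whole Galois group. This contradicts the linear independence of irreducible characters.
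\end{proof}

\begin{defn}
Write a trace function as $\varphi = \sum_V R_V\, t_V$ in this basis. We call $R_V$ the \emph{coefficient of $V$} in $\varphi$. The \emph{height} of $\varphi$ is $\hgt \varphi := \max_V \deg R_V$. The degree of a rational function is the degree of its numerator minus that of its denominator, and $\deg 0 = -\infty$.
\end{defn}

\subsection{First properties of the height}

\begin{lem}\label{lem:first}
Let $\varphi$ and $\psi$ be trace functions, and let $R \in \Qlbar(L)$.
\begin{enumerate}
\item $\hgt(\varphi + \psi) \le \max\{\hgt \varphi, \hgt \psi\}$ and $\hgt(R\varphi) = \deg R + \hgt \varphi$.
\item If all weights of a representation $V$ are at most $m$, then $\hgt t_V \le m$.
\item $\varphi\psi$ is a trace function, and $\hgt(\varphi\psi) \le \hgt \varphi + \hgt \psi$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) is immediate from the definition. For (2), each irreducible constituent of $V$ has the form $V'(-j)$ with $V'$ normalized and $j \le m$, and its trace is $p^j\, t_{V'}(p)$. For (3), apply (2) to tensor products of two normalized representations, and use (1).
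\end{proof}

\begin{ex}
The representations $V_{12}(11)$ and $V_{16}(15)$ are normalized, with traces $\tau(p)/p^{11}$ and $\tau_{16}(p)/p^{15}$. So $\tau$ has height $11$, although $\tau(p) = O(p^{11/2})$. More generally, \eqref{eq:birch} gives
\begin{equation}\label{eq:sigma}
\hgt \sigma_k \le k + 1 \qquad \text{for all } k \ge 0.
\end{equation}
\end{ex}

\section{Results on heights}\label{sect:results}

The example shows that the height of a trace function can be much larger than its order of growth. We now prove that this does not happen for measures of definable sets.

\subsection{Counting points on varieties}

Let $Y \to Z$ be a finite \'etale Galois cover of varieties over $\bbQ$ with group $G$, and let $\cC \subset G$ be stable under conjugation. After choosing a model over some ring $\bbZ[1/M]$, we can define
\[
\nu_{Y/Z,\cC}(p) := \#\{x \in Z(\Fp) \mid \Frob_x \in \cC\}.
\]
For large $p$, this does not depend on the model. The trivial cover gives the function $\#Z(\Fp)$.

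\begin{lem}\label{lem:var}
Put $\delta := \dim Z$ and $\nu := \nu_{Y/Z,\cC}$.
\begin{enumerate}
\item $\nu$ is a trace function of height at most $\delta$.
\item If $Z$ is normal, $Y$ is irreducible over $\bbQ$ and $\cC \ne \emptyset$, then $\nu(p)$ is not $O(p^{\delta - 1})$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) Write the indicator function of $\cC$ as a linear combination of irreducible characters of $G$. For large $p$, the Grothendieck--Lefschetz trace formula then expresses $\nu(p)$ as a fixed linear combination of traces of Frobenius on Galois-stable subspaces of the groups $H^i_c(Y_{\overline{\bbQ}}, \Qlbar)$.

Each irreducible constituent of these groups occurs in the cohomology of a smooth projective variety over $\bbQ$ of dimension at most $\delta$. This follows by induction on the dimension: take a smooth dense open subset of $Y$, compactify it by Hironaka's theorem, and use the long exact sequences for the two complements. By Faltings' theorem \cite{Fal2}, such constituents are Hodge--Tate with weights between $0$ and $\delta$. Now use Lemma~\ref{lem:first}~(2).

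(2) The model of $Z$ has dimension $\delta + 1$. By the Chebotarev theorem for schemes of finite type over $\bbZ$ \cite{Ser}, its closed points $x$ with $\Frob_x \in \cC$ have positive Dirichlet density. Hence the sum of $(\#k(x))^{-s}$ over these points tends to infinity as $s$ decreases to $\delta + 1$. The points whose residue field is not a prime field contribute a sum which converges for $s > \delta + \frac12$. So $\sum_p \nu(p)\, p^{-s}$ tends to infinity as well. This is impossible if $\nu(p) = O(p^{\delta-1})$.
\end{proof}

\subsection{Measures of definable sets}

We need two known results. The first one says that the motivic measure of a definable set lies in a semiring, and that it specializes to the $p$-adic measure. It builds on the cell decomposition of Pas \cite{Pas}.

\begin{lem}[{\cite[Theorem~10.1.1]{CL1}} and {\cite[Section~9]{CL2}}; see also \cite{GY}]\label{lem:CL}
Let $(X_p)_p$ be a definable family of subsets of $\Zp^r$. There are finitely many formulas $\phi_i$ in the language of rings and rational functions $R_i \in \bbQ(L)$, non-negative on the real interval $(1, \infty)$, such that for all large $p$,
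\[
\mu(X_p) = \sum_i R_i(p) \cdot \#\phi_i(\Fp).
\]
\end{lem}

The second one is Galois stratification.

\begin{lem}[{\cite[Chapter~30]{FJ}}; see also {\cite[Section~2]{DL}}]\label{lem:FJ}
Let $\phi$ be a formula in the language of rings with $r$ free variables. There are a finite partition of $\bbA^r_\bbQ$ into normal locally closed subvarieties $Z_a$, finite \'etale Galois covers $Y_a \to Z_a$ with $Y_a$ irreducible over $\bbQ$, and conjugation-stable subsets $\cC_a$ of their groups, with the following property. For all large $p$, a point $x \in Z_a(\Fp)$ satisfies $\phi$ if and only if $\Frob_x \in \cC_a$.
\end{lem}

\begin{proof}[Proof of Theorem~\ref{thm:def}]
Combining the two lemmas and omitting the terms which vanish identically, we get a finite sum
\[
\mu(X_p) = \sum_a R_a(p)\, \nu_a(p) \qquad \text{for all large } p.
\]
Here each $R_a$ is non-zero and positive at large arguments, and $\nu_a = \nu_{Y_a/Z_a, \cC_a}$ satisfies the hypotheses of Lemma~\ref{lem:var}~(2). By Lemma~\ref{lem:var}~(1), $\mu(X_p)$ is a trace function of height at most $\max_a (\deg R_a + \dim Z_a)$.

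Now suppose $\mu(X_p) = O(p^m)$. All summands are non-negative, so each of them is $O(p^m)$. Thus $\nu_a(p) = O(p^{m - \deg R_a})$. The exponent is an integer, so Lemma~\ref{lem:var}~(2) gives $m - \deg R_a \ge \dim Z_a$ for every $a$. Hence the height is at most $m$.
\end{proof}

\section{The main proofs}\label{sect:proofs}

\subsection{Idea of proof}

Let $B_p$ be the set of insoluble quartics which do not lie in $A_p$, so that
\begin{equation}\label{eq:split}
1 - \rho_{4,3}(p) = \mu(A_p) + \mu(B_p).
\end{equation}
Computing $\mu(B_p)$ would mean following all degenerate reductions through all powers of $p$. Instead, we show only that $\mu(B_p) = O(p^{-17})$. By Theorem~\ref{thm:def}, this bounds its height by $-17$.

On the other hand, Proposition~\ref{prop:A} expresses $\mu(A_p)$ through moments of $N$ up to the fifteenth one. By \eqref{eq:birch}, these contain $\tau(p)$. The resulting term is a multiple of $\tau(p)/p^{27}$. It is small, but its height is $-16$, so nothing in $\mu(B_p)$ can cancel it.

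We carry out these two steps in the next two subsections. The last subsection checks that the term also survives restriction to a Chebotarev class.

\subsection{The other insoluble quartics}

\begin{prop}\label{prop:B}
The measure $\mu(B_p)$ is $O(p^{-17})$. It is a trace function of height at most $-17$.
\end{prop}

\begin{proof}
The family $(B_p)_p$ is definable, so by Theorem~\ref{thm:def} it suffices to prove the estimate. Let $p$ be large, and let $f \in B_p$ with $\bar f \ne 0$.

The form $\bar f$ has no geometrically irreducible factor of multiplicity one which is defined over $\Fp$. Indeed, by the Lang--Weil estimate, such a factor would have $p^2 + O(p^{3/2})$ zeros in $\bbP^3(\Fp)$. Only $O(p)$ of them are singular points of $\bar f = 0$, and any other one would lift by Hensel's lemma.

So if we factor $\bar f$ over $\Fpbar$, no degree occurs exactly once among the factors. The degrees are therefore $(1,1,1,1)$ or $(2,2)$. In the second case, the two factors are proportional, or they are conjugate over $\mathbb{F}_{p^2}$ up to scalars. Consequently, every $f \in B_p$ falls under one of the following three cases.

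\smallskip

(a) \emph{Over $\Fpbar$, the form $\bar f$ is zero, a product of linear forms or a square.}
These forms lie in a fixed subvariety of $\bbA^{35}$ of dimension $13$. The corresponding $f$ have measure $O(p^{13-35})$.

\smallskip

(b) \emph{We have $\bar f = q(g_1, g_2)$, where $q$ is anisotropic and the quadratic forms $g_1, g_2$ over $\Fp$ are linearly independent but do not meet transversally.}
The pencils of quadrics form a Grassmannian of dimension $16$, and the non-transversal ones form a proper closed subset. So there are $O(p^{15})$ such pencils over $\Fp$. Each gives $O(p^3)$ forms $\bar f$. The corresponding $f$ have measure $O(p^{18-35})$.

\smallskip

(c) \emph{The form $\bar f$ is elliptic.}
There are $O(p^{19})$ such forms; fix one, with curve $C$. By Lemma~\ref{lem:lift}, the section $s_f$ has a zero in $C(\Fp)$, but no simple one. So it vanishes to order at least two at some point of $C(\Fp)$. At a given point this has probability $p^{-2}$, by Riemann--Roch, and $C$ has $O(p)$ rational points. The corresponding $f$ have measure $O(p^{19-35-1})$.

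\smallskip

All three contributions are $O(p^{-17})$.
\end{proof}

\subsection{The terms of maximal height}

\begin{proof}[Proof of Theorem~\ref{thm:top}]
By \eqref{eq:split} and Proposition~\ref{prop:B}, it suffices to determine $\mu(A_p)$ modulo trace functions of height at most $-17$. Since $\deg \kappa = -33$, we have to determine the sum in Proposition~\ref{prop:A} modulo trace functions of height at most $16$.

We first dispose of the terms with $n_2$ and $n_4$. An elliptic curve $E$ has exactly $(p-1)/\#\Aut E$ equations of the form $y^2 = x^3 + ax + b$. So for $e \in \{2,4\}$ and $i \ge 0$, the sum
\[
(p-1) \sum_E \frac{n_e N^i}{\#\Aut E}
\]
counts the non-singular equations of this form together with a point of order $e$ and $i$ arbitrary points. This is the number of $\Fp$-points of a variety over $\bbQ$ of dimension $i + 2$. The polynomials $b_2$ and $b_4$ have degree at most $7$. By Lemma~\ref{lem:var}~(1), these terms have height at most $9$, and we may ignore them.

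Next, substitute $p = \alpha\beta$ and $N = (\alpha-1)(\beta-1)$ in \eqref{eq:W}. This turns $W$ into a symmetric polynomial in $\alpha$ and $\beta$ of degree at most $16$ in each variable. The polynomials $(\alpha\beta)^i P_k$ are a basis of the symmetric polynomials. The term of highest degree in $\alpha$ of $(\alpha\beta)^i P_k$ is $\alpha^{i+k}\beta^i$. Hence
\[
W = \sum_{i + k \le 16} w_{i,k}\, (\alpha\beta)^i P_k
\qquad \text{with } w_{i,k} \in \bbQ,
\]
and $w_{i,16-i}$ is the coefficient of $\alpha^{16}\beta^i$ in $W$. Summing over $E$ gives
\[
\sum_E \frac{W(p,N)}{\#\Aut E} = \sum_{i+k \le 16} w_{i,k}\, p^i \sigma_k(p).
\]
By \eqref{eq:sigma}, the terms with $i + k \le 15$ have height at most $16$. For $i + k = 16$ we use \eqref{eq:birch}. Modulo height at most $16$, we are left with
\begin{equation}\label{eq:left}
w_{16,0}\, p^{17} - w_{6,10}\, p^6 \tau(p) - w_{2,14}\, p^2 \tau_{16}(p) - w_{0,16} \tr(T_p \mid S_{18}).
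\end{equation}

It remains to compute four coefficients. As a polynomial in $\alpha$, the binomial coefficient $\binom{N}{j}$ has leading term $\alpha^j (\beta-1)^j / j!$. So the coefficient of $\alpha^{16}$ in $W$ is
\[
\sum_{i=0}^{16} w_{i,16-i}\, \beta^i
= \sum_{j=0}^{15} \frac{(1-\beta)^j \beta^{16-j}}{j!} + \frac{\beta(\beta-1)^{15}}{16!}.
\]
Comparing the coefficients of $\beta^{16}$, $\beta^6$, $\beta^2$ and $\beta^0$ yields
\begin{align*}
w_{16,0} &= \sum_{j=0}^{16} \frac{(-1)^j}{j!},\\
w_{6,10} &= \sum_{j=10}^{15} \frac{(-1)^j}{10!\,(j-10)!} + \frac{1}{16!}\binom{15}{5}
= \frac{1}{10!}\Big(\frac{11}{30} + \frac{1}{1920}\Big) = \frac{47}{128 \cdot 10!},\\
w_{2,14} &= \frac{1}{14!} - \frac{15}{15!} + \frac{15}{16!} = \frac{15}{16!},\\
w_{0,16} &= 0.
\end{align*}
Finally, \eqref{eq:left} has height $17$, and $\kappa(p) - \frac12 p^{-33}$ has degree at most $-34$. So modulo height at most $-17$, the measure $\mu(A_p)$ is $\frac12 p^{-33}$ times \eqref{eq:left}. This is the formula of the theorem.
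\end{proof}

\begin{rem}
By Lemma~\ref{lem:basis}, the coefficient of $\tau(p)$ in $\rho_{4,3}(p)$ is a well-defined rational function. Theorem~\ref{thm:top} says that its leading term is $\frac{47}{256 \cdot 10!}\, p^{-27}$.
\end{rem}

\subsection{Proof of non-rationality}

For $K = \bbQ$, Theorem~\ref{thm:main} follows at once from this remark. In general, we multiply by the indicator function of the Chebotarev class.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $\iota$ be the indicator function of the set of primes with Frobenius class $\cC$. We have $\iota = \sum_U a_U\, t_U$ with $a_U \in \Qlbar$, where $U$ runs through the irreducible representations of $\Gal(K/\bbQ)$. These are normalized, so $\hgt \iota = 0$. The trivial representation has the coefficient $a_1 = \#\cC/[K:\bbQ] \ne 0$.

Suppose that $R$ exists. Then
\begin{equation}\label{eq:iota}
\iota \cdot (1 - \rho_{4,3}) = \iota \cdot (1 - R).
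\end{equation}
We compare the coefficients of the normalized representation $V := V_{12}(11)$, whose weights are $-11$ and $0$. On the right hand side the coefficient is zero. On the left hand side, we insert Theorem~\ref{thm:top} and consider the four terms in turn.

The constant in the bracket contributes nothing, since $V$ does not occur in $\iota$.

The term with $\tau_{16}$ contributes nothing either. Every constituent of $V_{16}(15) \otimes U$ has its weights in $\{-15, 0\}$, so none of them is a Tate twist of $V$.

For the term with $\tau$, we need the constituents of $V \otimes U$. Their weights lie in $\{-11, 0\}$, so the only Tate twist of $V$ which can occur is $V$ itself. The restriction of $V \otimes U$ to $\Gal(\overline{\bbQ}/K)$ is a sum of copies of the irreducible restriction of $V$. In particular, $V \otimes U$ is semisimple, and the multiplicity of $V$ is the dimension of the Galois invariants of $\End(V) \otimes U$. By Schur's lemma, the invariants of $\Gal(\overline{\bbQ}/K)$ in $\End(V)$ are the scalars. So the multiplicity is $1$ if $U$ is trivial and $0$ otherwise. Thus this term contributes
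\[
-a_1 \cdot \frac{47}{256 \cdot 10!} \cdot L^{-16}.
\]

By Lemma~\ref{lem:first}~(3), the last term $\iota\varepsilon$ has height at most $-17$. So it contributes a rational function of degree at most $-17$.

Altogether, the coefficient of $V$ on the left hand side of \eqref{eq:iota} has degree $-16$. In particular it is non-zero, which contradicts Lemma~\ref{lem:basis}.
\end{proof}

\section{Possible generalizations}\label{sect:open}

\subsection{Other families}

Theorem~\ref{thm:def} applies to any definable family. To show that a density is not rational, it therefore suffices to find a non-trivial representation in a part of the measure whose height exceeds the order of growth of the rest. For double planes branched along a sextic, and for surfaces of degree $7$ in $\bbP^3$, the largest insoluble family also seems to be governed by a curve of genus one. We expect the same argument to work there, but we have not carried it out.

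For surfaces of even degree $d \ge 6$, the quartic curve gets replaced by a complete intersection of two surfaces of degree $d/2$. We expect $\rho_{d,3}$ to be non-rational too, but we know no substitute for \eqref{eq:birch}. We also leave open whether $\rho_{d,2}$ is rational for plane curves of degree $d \ge 4$.

\subsection{An asymptotic formula}

Theorem~\ref{thm:top} bounds the height of $\varepsilon$ and says nothing more about it. It seems plausible that
\[
\rho_{4,3}(p) = F(1/p) + \frac{47}{256 \cdot 10!} \cdot \frac{\tau(p)}{p^{27}} + O(p^{-22})
\]
for some polynomial $F$. This would make $\tau(p)$ visible in the numerical values of the density. A proof would require an analysis of cases (b) and (c) in Proposition~\ref{prop:B} to five more orders in $p$.

\begin{thebibliography}{99}

\bibitem{AKK}
S.~Arango-Pi\~neros, C.~Keyes, A.~Kobin, On $p$-adic solubility of $Ax^\ell + By^m + Cz^n = 0$, arXiv:2608.18525.

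\bibitem{BK1}
L.~Beneish, C.~Keyes, On the proportion of locally soluble superelliptic curves, Finite Fields Appl. \textbf{85} (2023) 102128.

\bibitem{BK2}
L.~Beneish, C.~Keyes, How often does a cubic hypersurface have a rational point?, arXiv:2405.06584.

\bibitem{BCF1}
M.~Bhargava, J.~Cremona, T.~Fisher, The proportion of plane cubic curves over $\bbQ$ that everywhere locally have a point, Int. J. Number Theory \textbf{12} (2016) 1077--1092.

\bibitem{BCF2}
M.~Bhargava, J.~Cremona, T.~Fisher, The proportion of genus one curves over $\bbQ$ defined by a binary quartic that everywhere locally have a point, Int. J. Number Theory \textbf{17} (2021) 903--923.

\bibitem{BCFG}
M.~Bhargava, J.~Cremona, T.~Fisher, S.~Gajovi\'c, The density of polynomials of degree $n$ over $\Zp$ having exactly $r$ roots in $\Qp$, Proc. London Math. Soc. \textbf{124} (2022) 713--736.

\bibitem{BCFJK}
M.~Bhargava, J.~Cremona, T.~Fisher, N.~Jones, J.~Keating, What is the probability that a random integral quadratic form in $n$ variables has an integral zero?, Int. Math. Res. Not. (2016) 3828--3848.

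\bibitem{Bir}
B.~J. Birch, How the number of points of an elliptic curve over a fixed prime field varies, J. London Math. Soc. \textbf{43} (1968) 57--60.

\bibitem{BE}
T.~van~den Bogaart, B.~Edixhoven, Algebraic stacks whose number of points over finite fields is a polynomial, in: Number fields and function fields, Progr. Math. \textbf{239}, Birkh\"auser, 2005, 39--49.

\bibitem{CL1}
R.~Cluckers, F.~Loeser, Constructible motivic functions and motivic integration, Invent. Math. \textbf{173} (2008) 23--121.

\bibitem{CL2}
R.~Cluckers, F.~Loeser, Constructible exponential functions, motivic Fourier transform and transfer principle, Ann. of Math. \textbf{171} (2010) 1011--1065.

\bibitem{Del}
P.~Deligne, Formes modulaires et repr\'esentations $\ell$-adiques, S\'eminaire Bourbaki 1968/69, Exp.~355, Lecture Notes in Math. \textbf{179}, Springer, 1971, 139--172.

\bibitem{DL}
J.~Denef, F.~Loeser, Definable sets, motives and $p$-adic integrals, J. Amer. Math. Soc. \textbf{14} (2001) 429--469.

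\bibitem{Fal1}
G.~Faltings, Hodge--Tate structures and modular forms, Math. Ann. \textbf{278} (1987) 133--149.

\bibitem{Fal2}
G.~Faltings, $p$-adic Hodge theory, J. Amer. Math. Soc. \textbf{1} (1988) 255--299.

\bibitem{FHP}
T.~Fisher, W.~Ho, J.~Park, Everywhere local solubility for hypersurfaces in products of projective spaces, arXiv:1911.09623.

\bibitem{FJ}
M.~Fried, M.~Jarden, Field arithmetic, third edition, Springer, 2008.

\bibitem{GY}
J.~Gordon, Y.~Yaffe, An overview of arithmetic motivic integration, arXiv:0811.2160.

\bibitem{Ito}
T.~Ito, Stringy Hodge numbers and $p$-adic Hodge theory, Compos. Math. \textbf{140} (2004) 1499--1517.

\bibitem{KP}
N.~Kaplan, I.~Petrow, Elliptic curves over a finite field and the trace formula, Proc. London Math. Soc. \textbf{115} (2017) 1317--1372.

\bibitem{LW}
J.~Li, D.~Wan, Counting subset sums of finite abelian groups, J. Combin. Theory Ser.~A \textbf{119} (2012) 170--182.

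\bibitem{Pas}
J.~Pas, Uniform $p$-adic cell decomposition and local zeta functions, J. Reine Angew. Math. \textbf{399} (1989) 137--172.

\bibitem{PV}
B.~Poonen, J.~F. Voloch, Random Diophantine equations, in: Arithmetic of higher-dimensional algebraic varieties, Progr. Math. \textbf{226}, Birkh\"auser, 2004, 175--184.

\bibitem{Rib}
K.~Ribet, Galois representations attached to eigenforms with Nebentypus, in: Modular functions of one variable V, Lecture Notes in Math. \textbf{601}, Springer, 1977, 17--51.

\bibitem{Ser}
J.-P. Serre, Zeta and $L$ functions, in: Arithmetical algebraic geometry, Harper \& Row, 1965, 82--92.

\end{thebibliography}

\end{document}
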